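\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{A three-dimensional Frey representation for twisted sums of two cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

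\begin{abstract}
We show that the equation
$$x^3+y^3=3z^n$$
has no solution in non-zero coprime integers for any $n\ge 3$. The same holds for $x^3+y^3=3^kz^p$ whenever $k\ge 8$ and $p\ge 11$ is prime.

For these equations the usual Frey curve is obstructed by the identity $2^3+1^3=9$. We pair it with a second Frey object, a three-dimensional Galois representation of $\Q(\sqrt{-3})$ occurring in the cohomology of a surface. We do not need this representation to be automorphic. Instead, we lift its reduction to a compatible system ramified only at $3$, and exclude that system with a discriminant bound.
\end{abstract}

\maketitle

\section{Introduction}

The modular method reduces a Diophantine equation to a finite list of newforms, each of which must then be excluded. Its scope is therefore limited by arithmetic identities that resemble solutions closely enough to contribute a newform to the list. A standard example is the generalized Fermat equation
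\begin{equation}\label{E:33n}
x^3+y^3=Cz^n, \qquad n\ge 3,
\end{equation}
where $C$ is a fixed positive integer. We call a solution $(a,b,c)\in\Z^3$ \emph{primitive} if $\gcd(a,b)=1$, and \emph{non-trivial} if $abc\neq0$.

Darmon and Granville \cite{DG} attached a Frey curve to sums of two cubes, and Kraus \cite{Kra} used it to study the case $C=1$. One newform survives his analysis, namely the one coming from
\begin{equation}\label{E:pseudo}
2^3+1^3=3^2 .
\end{equation}
It can be excluded one exponent at a time, and for prime exponents in suitable congruence classes. In this way Chen and Siksek \cite{CS} reached all $n\le 10^9$, and Freitas \cite{Fre} treated the odd primes $n\equiv 2\pmod 3$. A formal proof of Beal's conjecture, which contains the case $C=1$, has recently been announced by OpenAI (as reported in \cite{Chi}). That conjecture concerns equations without coefficients, and we do not use it.

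For $C$ a power of a prime $q\geq 5$, Bennett, Luca and Mulholland \cite{BLM} and Bennett, Bruni and Freitas \cite{BBF} showed that, for most $q$, equation \eqref{E:33n} has no non-trivial primitive solutions with large prime exponent. Their arguments rely on the presence of $q$ in the level. When $C$ is a power of $3$, the level is that of \eqref{E:pseudo} and the obstruction is back. As far as we know, \eqref{E:33n} has not been solved unconditionally for all large prime exponents for any $C=3^k$ with $k\geq 1$.

\subsection{The Diophantine results}

It is classical that $x^3+y^3=3z^3$ has no non-trivial solutions. Our first theorem extends this to every larger exponent.

\begin{theorem}\label{T:main}
For every integer $n\ge3$, the equation
\begin{equation}\label{E:main}
x^3+y^3=3z^n
\end{equation}
has no non-trivial primitive solutions.
\end{theorem}

The range of exponents is optimal, since $11^3+(-2)^3=3\cdot21^2$. Apart from four small exponents, Theorem~\ref{T:main} is a special case of the following result.

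\begin{theorem}\label{T:general}
Let $p\ge11$ be a prime and $k\ge0$ an integer. Every non-trivial primitive solution $(a,b,c)$ of
\begin{equation}\label{E:general}
x^3+y^3=3^kz^p
\end{equation}
satisfies $3^8\nmid a^3+b^3$. In particular, there are no such solutions when $k=1$ or $k\ge8$, and for any $k$ there are none with $3\mid c$.
\end{theorem}

Our method does not reach the solutions with $2\le k\le7$ and $3\nmid c$. For $k=2$, identity \eqref{E:pseudo} is such a solution.

The proof uses two Frey objects at once, in the spirit of the multi-Frey technique of Bugeaud, Mignotte and Siksek \cite{BMS}. The first is the curve of Darmon and Granville. The second is the surface
\[
x_1x_2x_3=a^3+b^3,\qquad w^3=3a-x_1-x_2-x_3 .
\]
Like the Frey representations of Darmon \cite{Dar}, its cohomology is hypergeometric, but the rank is three instead of two. The curve degenerates at $3$ as soon as $9\mid a^3+b^3$. For the surface, we obtain maximal degeneration when $3^8\mid a^3+b^3$, a condition which \eqref{E:pseudo} does not satisfy.

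All the computations in this paper can be checked by hand.

\section{Overview of the method}\label{S:overview}

\noindent{\bf Notation.} Let $\omega$ be a primitive cube root of unity, $K=\Q(\omega)$ and $\fq_3=(\sqrt{-3})$. We write $K_3$ for the completion of $K$ at $\fq_3$, $G_F$ for the absolute Galois group of a field $F$, and $v_\ell$ for the $\ell$-adic valuation with $v_\ell(\ell)=1$. The $p$-adic cyclotomic character and its reduction are both denoted by $\chi_p$. Frobenius elements are geometric, and $\chi_p^{-1}$ has Hodge--Tate weight $1$. We fix an embedding $K\subset\Qbar_p$. For a representation $\rho$ of $G_K$ over $\Qbar_p$, we write $\rhobar$ for its semisimplified reduction and $\rho^{\mathsf c}$ for its conjugate by complex conjugation.

Suppose that \eqref{E:general} has a non-trivial primitive solution with $3^8\mid a^3+b^3$. We proceed as follows.

\begin{itemize}
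\item[]{\bf Step 1: The Frey curve.} The modular method over $\Q$ gives information on the solution modulo $p$ and modulo $7$.
\item[]{\bf Step 2: The Frey surface.} We construct $\rho\colon G_K\to\GL_3(\Qbar_p)$, with maximal monodromy at $\fq_3$ and with $\rhobar$ unramified outside $3p$. The information modulo $p$ shows that $\rho$ is crystalline.
\item[]{\bf Step 3: Irreducibility.} The information modulo $7$ determines a Frobenius polynomial of $\rho$, and we deduce that $\rhobar|_{G_{K(\zeta_p)}}$ is irreducible.
\item[]{\bf Step 4: Changing the prime.} We place a lift of $\rhobar$ in a compatible system unramified outside $\fq_3$.
\item[]{\bf Step 5: Contradiction.} We show that the $3$-adic member of this system cannot exist.
\end{itemize}

Steps 4 and 5 follow the strategy of Khare--Wintenberger \cite{KW} and Dieulefait \cite{Die} for the first cases of Serre's conjecture. They do not involve the Diophantine equation, so we treat them first.

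\section{The change of prime argument}\label{S:switch}

In this section we prove the following result.

\begin{theorem}\label{T:galois}
Let $p\ge11$ be a prime and let $\rho\colon G_K\to\GL_3(\Qbar_p)$ be a continuous representation such that
\begin{enumerate}[\rm(i)]
\item $\rho^{\mathsf c}\cong\rho^\vee\otimes\chi_p^{-2}$;
\item $\rho$ is crystalline at the primes above $p$, with Hodge--Tate weights $0,1,2$ at each embedding;
\item the monodromy operator $N$ of $\rho|_{G_{K_3}}$ satisfies $N^2\neq0$;
\item $\rhobar$ is unramified outside $3p$.
\end{enumerate}
Then $\rhobar|_{G_{K(\zeta_p)}}$ is reducible.
\end{theorem}

\subsection{Representations in characteristic $3$}

We compare upper and lower bounds for discriminants, as in the work of Tate \cite{Tat} and Moon \cite{Moo}. The upper bound has to be fairly precise.

We recall a fact from local Kummer theory. Let $M$ be a finite extension of $K_3$ with maximal ideal $\fm$ and absolute ramification index $e$. The cubic character attached to $\gamma\in M^*$ has conductor exponent at most $3e/2+1$. If $\gamma\in1+\fm^i$ with $1\le i\le 3e/2$, the exponent is at most $3e/2+1-i$.

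\begin{lemma}\label{L:different}
Let $M/K_3$ be a finite Galois extension whose group $D$ has exponent dividing $3$ and nilpotency class at most $2$. Let $P\subset D$ be the inertia subgroup, and let $\delta$ be the value of $v_3$ on the different of $M/\Q_3$. Then $\delta\le 25/9$. Moreover, $\delta\le5/2$ if $P$ is abelian, and $\delta\le 11/6$ if $\#P\le3$.
\end{lemma}

\begin{proof}
Put $M_0=M^P$, a field with $e=2$. For an irreducible complex representation $\xi$ of $P$, let $s(\xi)$ be its Artin conductor exponent divided by its dimension. The conductor--discriminant formula gives
\begin{equation}\label{E:delta}
\delta=\frac12+\frac12\sum_\xi\frac{(\dim\xi)^2}{\#P}\,s(\xi).
\end{equation}
If $\dim\xi=1$ then $s(\xi)\le4$, and $s(\xi)=0$ for trivial $\xi$. This proves the last two assertions.

Let $W^i$ be the image of $1+\fq_3^i\calO_{K_3}$ in $K_3^*/K_3^{*3}$. The spaces $W^1\supset W^2\supset W^3$ have dimensions $3,2,1$. Class field theory gives a surjection $W^1\to P/[D,D]$. Since $[D,D]$ is central, commutators define an alternating map $W^1\times W^1\to[P,P]$. Composing with the central character of $\xi$ gives an alternating form $B_\xi$ on $W^1$, which vanishes exactly when $\dim\xi=1$.

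Suppose that $B_\xi\neq0$. Its radical is a line $R$, the dimension of $\xi$ is $3$, and $\xi(P)$ is the non-abelian group of order $27$ and exponent $3$. In particular $\det\xi=1$. Define an isotropic plane $H$ and an integer $i$ by
\[
(H,i)=\begin{cases}(W^2,1)&\text{if $W^2$ is isotropic for $B_\xi$,}\\ (R+W^3,2)&\text{otherwise.}\end{cases}
\]
Then $H$ corresponds to a totally ramified cyclic cubic extension $M_1/M_0$ with ramification break $i$, and $\xi$ is induced from a cubic character $\phi$ of $G_{M_1}$.

Let $\gamma\in M_1^*$ be a Kummer generator of $\phi$. As $\det \xi=1$, the character of $M_1^*$ corresponding to $\phi$ is trivial on $M_0^*$. By the projection formula for the Hilbert symbol, $N_{M_1/M_0}(\gamma)=\kappa^3$ for some $\kappa\in M_0^*$. Hilbert's Theorem~90 gives
\[
\gamma/\kappa=\sigma(\theta)/\theta\in1+\fm_{M_1}^i
\]
with $\theta\in M_1^*$ and $\sigma$ a generator of $\Gal(M_1/M_0)$. Since $M_1$ has $e=6$, the character $\phi'$ attached to $\gamma/\kappa$ has conductor exponent at most $10-i$. The conductor exponent of $\Ind\phi'$ is therefore at most $2(i+1)+10-i=12+i$. Now $\xi$ is the twist of the irreducible representation $\Ind\phi'$ by a character of conductor exponent at most $4$. Hence
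\[
s(\xi)\le 4+i/3 .
\]

Thus $s(\xi)\le14/3$ for all $\xi$, and $s(\xi)\le13/3$ when $W^2$ is isotropic. The latter condition says that the central character of $\xi$ is trivial on one given element of $[P,P]$. For the weights in \eqref{E:delta}, the restriction of the central character to $[P,P]$ is uniformly distributed. So the condition holds with total weight at least $1/3$, and
\[
\delta\le\frac12+\frac12\Bigl(\frac13\cdot\frac{13}3+\frac23\cdot\frac{14}3\Bigr)=\frac{25}9. \qedhere
\]
\end{proof}

\begin{proposition}\label{P:mod3}
Let $\overline r\colon G_K\to\GL_3(\Fbar_3)$ be continuous, semisimple and unramified outside $\fq_3$. If the semisimplification of $\overline r|_{G_{K_3}}$ is scalar, then $\overline r$ is scalar.
\end{proposition}

\begin{proof}
Let $G=\Gal(L/K)$ be the image of $\overline r$ in $\PGL_3(\Fbar_3)$. By semisimplicity, $G$ has no non-trivial normal $3$-subgroup. A decomposition group at $\fq_3$ is isomorphic to a group of unitriangular $3\times3$ matrices, so Lemma~\ref{L:different} applies to it.

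The root discriminant of $L$ is $3^\delta$. Poitou's unconditional bound for totally complex fields \cite{Poi} states that
\[
\delta\log3\ \ge\ \gamma_0+\log(4\pi)-6.860404\,[L:\Q]^{-2/3},
\]
where $\gamma_0$ is Euler's constant and $\gamma_0+\log(4\pi)=3.108239\ldots$. Since $[L:\Q]=2\,\#G$, we obtain
\begin{equation}\label{E:orders}
\#G\le668\ \text{ always},\qquad \#G\le41\ \text{ if $P$ is abelian},\qquad \#G\le7\ \text{ if $\#P\le3$}.
\end{equation}

Suppose that $27\mid\#G$, so that the prime-to-$3$ part of $\#G$ is at most $24$. If $G$ is solvable, its Fitting subgroup $\Gamma$ has order prime to $3$ and contains its own centralizer. A Sylow $3$-subgroup of $G$ then acts faithfully on the Frattini quotient of $\Gamma$. That quotient is a product of elementary abelian groups, of order at most $24$ and prime to $3$. The automorphism group of such a group never has order divisible by $27$.

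If $G$ is not solvable, it has a simple composition factor of order $60$, $168$, $360$, $504$ or $660$. Only $60$ has prime-to-$3$ part at most $24$, so $\#G=540$. A minimal normal subgroup must then be $A_5$, and its centralizer is a normal subgroup of order $9$. This is again impossible.

Therefore $27\nmid\#G$, so $P$ is abelian and $\#G\le41$. Every group of order $9$, $18$ or $36$ has a non-trivial normal $3$-subgroup. Hence $\#P\le3$ and $\#G\le7$. The same argument for the orders $3$ and $6$ gives $P=1$. So $L/K$ is solvable and unramified, and $L=K$ because $K$ has class number one.
\end{proof}

\subsection{Proof of Theorem~\ref{T:galois}}

Let $\calG_3=(\GL_3\times\GL_1)\rtimes\Z/2\Z$ be the group of \cite[\S2.1]{CHT}. Conjugate self-dual representations of $G_K$ correspond to homomorphisms $G_\Q\to\calG_3$ for which $G_K$ is the preimage of the identity component, and we only consider homomorphisms of this kind. Put $\mu=\chi_p^{-2}\delta_K$, where $\delta_K$ is the quadratic character of $K/\Q$. This character is odd.

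We need two results from the literature, which we state in the case at hand. Assume that $p\ge 2(3+1)$. Let $\overline r\colon G_\Q\to\calG_3(\Fbar_p)$ have multiplier $\mu$ modulo $p$, be unramified outside $3p$, and be irreducible on $G_{K(\zeta_p)}$.

\begin{itemize}
\item[(A)] For $\ell=3$ and $\ell=p$, let $r_\ell$ be a lift of $\overline r|_{G_{\Q_\ell}}$ to characteristic zero with multiplier $\mu$. Assume that $r_p$ is crystalline, regular and potentially diagonalizable. Then $\overline r$ has a lift with multiplier $\mu$ that is unramified outside $3p$ and, for $\ell=3,p$, lies on an irreducible component of the local lifting space containing $r_\ell$. For $\ell=p$ we mean the space of crystalline lifts with the weights of $r_p$.
\item[(B)] Let $\rho'\colon G_K\to\GL_3(\Qbar_p)$ be given by such a lift. Then $\rho'$ belongs to a strictly pure compatible system. Moreover, there is a finite Galois CM extension $F/K$ over which $\rho'$ is irreducible and is attached to a regular algebraic polarized cuspidal automorphic representation.
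\end{itemize}

Statement (A) is the lifting theorem of Barnet-Lamb, Gee, Geraghty and Taylor \cite[Theorem~4.3.1]{BLGGT}, in the version of Bellovin and Gee \cite[\S5.2]{BG}, which does not require $3$ and $p$ to split in $K$. Statement (B) is \cite[Theorems~4.5.1 and~5.5.1]{BLGGT}.

Now let $\rho$ satisfy (i)--(iv), and suppose that $\rhobar|_{G_{K(\zeta_p)}}$ is irreducible. The pairing given by (i) is symmetric because the dimension is odd. So $\rho$ extends to a homomorphism $r\colon G_\Q\to\calG_3(\overline{\Z}_p)$ with multiplier $\mu$ \cite[\S2.1]{CHT}. By (ii), $r$ is in the Fontaine--Laffaille range at $p$, hence potentially diagonalizable \cite[Lemma~1.4.3]{BLGGT}. We apply (A) with $r_\ell=r|_{G_{\Q_\ell}}$, and then (B). This gives $\rho'$ and its compatible system, which is pure of weight $2$ in view of the multiplier.

We claim that $\rho'$ still satisfies (iii). The condition $N^2\neq0$ is open, so it holds on a dense subset of the chosen component at $3$. On this subset, the eigenvalues of a Frobenius element of $G_{K_3}$ have the form $\alpha,3\alpha,9\alpha$. That is a closed condition, so it holds for $\rho'$. Purity then forces $N^2\neq0$.

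Let $\varrho\colon G_K\to\GL_3(\Qbar_3)$ be a $3$-adic member of the system. For any prime $\fq$ of $K$, solvable descent \cite[Lemma~2.2.2]{BLGGT} shows that $\rho'$ is automorphic over the decomposition field of a prime of $F$ above $\fq$. Local-global compatibility, both away from and at the coefficient characteristic \cite{Car1,Car2}, then shows that $\rho'$ and $\varrho$ have matching Frobenius-semisimple Weil--Deligne representations at $\fq$. Hence $\varrho$ is unramified outside $\fq_3$. At $\fq_3$ it is potentially semistable, with Hodge--Tate weights $0,1,2$ at both embeddings and with $N^2\neq0$.

After a twist by a finite order character, $\varrho|_{G_{K_3}}$ is semistable. The eigenvalues of $\varphi$ on its filtered $(\varphi,N)$-module are $\beta,3\beta,9\beta$, and admissibility gives $v_3(\beta)=0$. The submodules $\ker N$ and $\ker N^2$ have Newton numbers $0$ and $1$. These are the smallest Hodge numbers possible in ranks one and two, so both submodules are admissible. Therefore
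\begin{equation}\label{E:flag}
\varrho|_{G_{K_3}}\cong\eta\otimes\begin{pmatrix}1&*&*\\0&\chi_3^{-1}&*\\0&0&\chi_3^{-2}\end{pmatrix}
\end{equation}
for some character $\eta$. As $\chi_3$ is trivial modulo $3$ on $G_K$, Proposition~\ref{P:mod3} shows that $\overline\varrho$ is scalar. So the projective image of $\varrho$ is a pro-$3$ group.

We conclude with a class field theory argument of the kind used in \cite{FKS}. If the projective image of $G_{K_3}$ were a proper subgroup, it would lie in an open normal subgroup of index $3$, and $K$ would have an unramified cyclic cubic extension. So $G_{K_3}$ and $G_K$ have the same projective image, and the flag in \eqref{E:flag} is stable under $G_K$. Its first step is a character of $G_K$ whose Hodge--Tate weights are zero, hence of finite order. This contradicts purity of weight $2$. \qed

\section{A multi-Frey approach to the equation $x^3+y^3=3^kz^p$}

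In this section $p\ge5$ is a prime and $(a,b,c)$ is a non-trivial primitive solution of \eqref{E:general}. We put
\[
m=a^3+b^3=(a+b)(a^2-ab+b^2)
\]
and assume that $3\mid m$. Then $3\mid a+b$ and $v_3(a^2-ab+b^2)=1$, so $9\mid m$. The integers $a,b,m$ are pairwise coprime, and $p\mid v_\ell(m)$ for every prime $\ell\ne3$.

\subsection{The Frey curve over $\Q$}

The first result of this subsection is essentially due to Kraus \cite{Kra}. We include the proof because our coefficient differs from his. Let $E$ be the quadratic twist by $-3$ of the curve
\begin{equation}\label{E:frey}
Y^2=X^3+3abX+b^3-a^3 .
\end{equation}
This model has the $2$-torsion point $(a-b,0)$ and the invariants
\[
c_4=-144ab,\qquad c_6=864(a^3-b^3),\qquad \Delta=-432m^2,\qquad j=\frac{2^83^3(ab)^3}{m^2}.
\]
We may exchange $a$ and $b$, and change the sign of $(a,b,c)$. So we assume in this subsection that $b\equiv1\pmod4$ if $m$ is odd, and $b\equiv-1\pmod4$ if $m$ is even.

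Let $W\colon Y^2=(X-1)(X^2-4)$, a curve of conductor $24$. We have $a_5(W)=-2$ and $a_7(W)=0$.

\begin{lemma}\label{L:24}
The representation $\rhobar_{E,p}$ on the $p$-torsion of $E$ is irreducible and isomorphic to $\rhobar_{W,p}$.
\end{lemma}

\begin{proof}
At a prime $\ell\ge5$, the curve $E$ is semistable and $p\mid v_\ell(\Delta)$. At $3$ we have $v_3(j)<0$ and $v_3(c_6)=3$, so the twist $E$ has multiplicative reduction.

If $m$ is even, then $v_2(m)\ge5$. Hence $v_2(j)<0$ and $-c_6/2^6\equiv1\pmod 4$, and the reduction at $2$ is multiplicative. If $m$ is odd, then $a$ is even and $v_2(\Delta)=4$. After the substitution $Y\mapsto Y+1$, Tate's algorithm gives type III if $v_2(a)=1$ and type IV otherwise. The conductor exponent at $2$ is then $3$ or $2$.

Suppose that $\rhobar_{E,p}$ is reducible. Then $E$ has a rational cyclic isogeny of degree $2p$ and non-integral $j$-invariant, which forces $p=5$ \cite{Maz,Ken}. If $m$ is odd, the image of inertia at $2$ has order divisible by $3$, because the reduction is potentially good and $3\nmid v_2(\Delta)$. But a Borel subgroup of $\GL_2(\F_5)$ has order $80$. If $m$ is even, $E$ is semistable, so $E$ or a $5$-isogenous curve has a rational point of order $5$ \cite[\S5.4]{Ser}. Since $\Delta\in-3\Q^{*2}$, that curve has full $2$-torsion over $K$. But $\Z/2\Z\times\Z/10\Z$ does not embed in the group of $K$-points of an elliptic curve \cite{Naj}.

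By modularity and level lowering \cite{BCDT,Rib}, $\rhobar_{E,p}$ arises from a newform of weight $2$, trivial character and level dividing $24$. The only such newform is that of $W$.
\end{proof}

The curve $W$ is the obstruction caused by \eqref{E:pseudo}. Although we cannot discard it, it gives us the two facts needed for the second Frey object.

\begin{proposition}\label{P:local}
We have $p\nmid m$. If $p\ge11$, then $7\nmid abm$ and $m\equiv2a^3\pmod 7$.
\end{proposition}

\begin{proof}
For the first claim we use the parity argument of Billerey, Chen, Dieulefait and Freitas \cite[\S6]{BCDF}. If $p\mid m$, then $E$ has multiplicative reduction at $p$, and Lemma~\ref{L:24} gives $a_p(W)\equiv\pm1\pmod p$ (see also \cite[Proposition~3]{KO}). This is false for $p=5$. For $p\ge7$, the Hasse bound would give $a_p(W)=\pm1$. But $a_p(W)$ is even, since $W$ has a rational point of order $2$.

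Let $p\ge11$. If $7\mid m$, then $0=a_7(W)\equiv\pm8\pmod p$, which is false. So $E$ has good reduction at $7$ and $a_7(E)\equiv 0\pmod p$, whence $a_7(E)=0$. Curves over $\F_7$ with $j=0$ are ordinary, so $7\nmid ab$. Finally $a^3,b^3\equiv\pm1$ and $a^3+b^3\not\equiv0\pmod 7$, so $a^3\equiv b^3\pmod 7$.
\end{proof}

\subsection{The Frey surface over $\Q(\sqrt{-3})$}

For the rest of this section we assume that $p\ge11$ and $3^8\mid m$. Proposition~\ref{P:local} is symmetric in $a$ and $b$. We therefore drop the previous normalization and assume instead that
\[
p\nmid bm .
\]
Consider the affine surfaces
\[
T\colon x_1x_2x_3=m,\qquad U=T\setminus\{f=0\},\qquad Y\colon w^3=f \ \text{ over } U,
\]
where $f=3a-x_1-x_2-x_3$. The group $\mu_3$ acts on $Y$ through $w$. For a non-trivial character $\nu$ of $\mu_3$, let $V_\nu$ be the $\nu$-eigenspace in $H^2_c(Y_{\Qbar},\Qbar_p)$. We fix one such $\nu$, and denote by $\rho$ the representation of $G_K$ on $V_\nu$.

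We first describe a compactification. The cubic surface $x_1x_2x_3=mx_0^3$ is toric, with three singular points of type $A_2$. In its minimal resolution $S$, the complement $\partial S$ of $T$ is a cycle of nine rational curves, and $f$ has a simple pole along each of them. The zero locus $Z$ of $f$ is a plane cubic meeting $\partial S$ transversally in three points. In characteristic different from $3$, it can only be singular at $x_1=x_2=x_3=a$, which requires $m=a^3$. Thus $Z+\partial S$ is a relative normal crossings divisor over $\Z[1/3bm]$, and $Y\to U$ is totally ramified along each of its components.

The normalization of $S$ in $Y$ has tame cyclic quotient singularities above the crossings. Their toric resolution gives a $\mu_3$-equivariant compactification $X$ of $Y$, smooth and projective over $\Z[1/3bm]$. Each component of $X\setminus Y$ is stable under $\mu_3$.

\begin{lemma}\label{L:basic}
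The space $V_\nu$ has dimension $3$ and is equal to the $\nu$-eigenspace of $H^2(X_\Qbar,\Qbar_p)$. The $\nu$-eigenspace of $H^i_c(Y_\Qbar,\Qbar_p)$ vanishes for $i\ne2$. The representation $\rho$ satisfies conditions {\rm(i)} and {\rm(ii)} of Theorem~\ref{T:galois}.
\end{lemma}

\begin{proof}
The rank one local system on $U$ defined by $\nu$ has non-trivial monodromy along every component of $Z+\partial S$. So its cohomology groups with and without compact supports agree. As $U$ is smooth and affine, they are concentrated in degree $2$. The Euler characteristics of $T$ and $Z\cap T$ are $0$ and $-3$, so $\dim V_\nu=3$.

The composite $H^2_c(Y)_\nu\to H^2(X)_\nu\to H^2(Y)_\nu$ is an isomorphism. The second map is injective, because the classes of the boundary curves are $\mu_3$-invariant. Hence $V_\nu=H^2(X)_\nu$, which is crystalline at $p$ since $p\nmid3bm$. Complex conjugation exchanges $V_\nu$ and $V_{\nu^{-1}}$, and Poincar\'e duality pairs these two spaces. This proves (i).

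Put $\Omega=dx_1\wedge dx_2/x_1x_2$. A rational $2$-form on which $\mu_3$ acts by a non-trivial character has the shape $g\,w^{-i}\Omega$, with $i\in\{1,2\}$ and $g$ a rational function on $S$. The form $w^{-i}\Omega$ vanishes to order $2-i$ above $Z$ and to order $i-1$ above $\partial S$. A pole of $g$ along one of these curves would contribute a pole of order at least $3$. Quotient singularities impose no further condition, so $g\,w^{-i}\Omega$ is holomorphic on $X$ if and only if $g$ is constant. Both eigenspaces therefore have $h^{2,0}=1$. By Hodge symmetry both have $h^{0,2}=1$, and so $h^{1,1}=1$. This proves (ii).
\end{proof}

\begin{lemma}\label{L:unramified}
Let $\fq\nmid3p$ be a prime of $K$. If $\fq\nmid m$, then $\rho$ is unramified at $\fq$. If $\fq\mid m$, then inertia at $\fq$ acts unipotently and $\rhobar$ is unramified at $\fq$.
\end{lemma}

\begin{proof}
Replace $(a,m)$ by variables $(s,t)$. The compactification above shows that the spaces $V_\nu$ form a lisse sheaf on the complement of $t(s^3-t)=0$ in the affine plane over $\calO_K[1/3p]$.

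We compute its local monodromy over $\mathbb C$. For $|t/s^3|$ small, integrate $w^{-2}\Omega$ over a lift of the torus $|x_1|=|x_2|=|x_3|$. Up to a non-zero constant, the result is
\[
s^{-2/3}\sum_{n\ge0}\frac{(2/3)_{3n}}{n!^3}\Bigl(\frac{t}{27s^3}\Bigr)^n
= s^{-2/3}\,{}_3F_2\Bigl(\frac29,\frac59,\frac89;\,1,1;\,\frac t{s^3}\Bigr).
\]
The corresponding hypergeometric equation is irreducible of order $3$. Its monodromy is unipotent at $0$, and at $1$ it is a pseudo-reflection with exponent $2-\frac{15}9=\frac13$ \cite[\S\S2--3]{BH}. The two eigenspaces have rank $3$ and are dual to each other. So for both of them the monodromy $g_0$ around $t=0$ is unipotent, and the monodromy $g_1$ around $t=s^3$ has order $3$.

The point $(a,m)$ does not reduce to $(0,0)$ modulo $\fq$. Away from the origin, the two divisors are smooth and disjoint. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the image of inertia at $\fq$ is topologically generated by a conjugate of $g_0^{v_\fq(m)}$ if $\fq\mid m$, and of $g_1^{v_\fq(a^3-m)}$ otherwise. The second element is trivial, since $a^3-m=-b^3$. The first has trivial reduction, since $p\mid v_\fq(m)$.
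\end{proof}

The next proposition is the only place where the hypothesis $3^8\mid m$ is used.

\begin{proposition}\label{P:steinberg}
The representation $\rho$ satisfies condition {\rm(iii)} of Theorem~\ref{T:galois}. The semisimplification of $\rho|_{G_{K_3}}$ is $\psi\oplus\psi\chi_p^{-1}\oplus\psi\chi_p^{-2}$, where $\psi^3=1$.
\end{proposition}

\begin{proof}
We work with Berkovich spaces over $\mathbb C_3$. The valuations $r_i=v_3(x_i)$ define a proper map from $T^\an$ to the real plane $r_1+r_2+r_3=v_3(m)$. The monomial valuations give a continuous section $\sigma$ of this map, with values in $U^\an$. As $v_3(m)>15/2$, the open triangle
\[
\Theta=\{r_1,r_2,r_3>5/2\}
\]
is non-empty. Write $f=3a(1-g)$, where $g=(x_1+x_2+x_3)/3a$, and recall that $3\nmid a$.

Above $\Theta$ we have $v_3(g)>3/2$, so the binomial series for $(1-g)^{1/3}$ converges. The part of $Y^\an$ above $\Theta$ is therefore a disjoint union of three open sets, permuted cyclically by $\mu_3$, each mapping properly onto $\Theta$. Collapsing the complement of these sets to a point gives a continuous map
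\[
\Phi\colon |X^\an|\longrightarrow \Lambda ,
\]
where $\Lambda$, a wedge of three $2$-spheres, is the one-point compactification of $\Theta\sqcup\Theta\sqcup\Theta$. The map $\Phi$ is equivariant for $\mu_3$ and for $G_{K_3}$, which permutes the three copies of $\Theta$ as it permutes the cube roots of $3a$.

We claim that $\sigma(r)$ has only one preimage in $Y^\an$ when $r$ lies on the boundary of $\Theta$. We may assume that $r_1=5/2<r_3$. Put $\varpi=\sqrt{-3}$ and $h=-g/\varpi^3$, a unit at $\sigma(r)$. The residue field of $\sigma(r)$ is a rational function field $\Fbar_3(\xi_1)$ or $\Fbar_3(\xi_1,\xi_2)$, with generators chosen so that $h$ reduces to $\xi_1$ or to $\xi_1+\xi_2$. A cube root of $1-g$ would have the form $1+\varpi y$, where
\[
y^3-\varpi y^2-y=h .
\]
This equation has no solution in the residue field, which proves the claim.

It follows that the preimage $\Sigma\subset|X^\an|$ of $\sigma(\overline\Theta)$ consists of three closed discs glued along their boundary. The restriction of $\Phi$ to $\Sigma$ collapses this boundary. Hence the composite
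\[
H^2(\Lambda,\Qbar_p)_\nu\longrightarrow H^2(|X^\an|,\Qbar_p)_\nu\longrightarrow H^2(\Sigma,\Qbar_p)_\nu
\]
is an isomorphism of one-dimensional spaces. By a theorem of Berkovich \cite[Theorem~1.1]{Ber}, the natural map from $H^2(|X^\an|,\Q_p)$ to $H^2(X_{\Qbar_3},\Q_p)$ is injective. So $V_\nu$ contains a line on which $G_{K_3}$ acts by a character $\psi$ with $\psi^3=1$.

This line has weight $0$. The weight-monodromy conjecture is known for surfaces \cite{RZ,dJ}, so the line lies in the image of $N^2$. Both assertions follow, since $\dim V_\nu=3$.
\end{proof}

\subsection{Irreducibility}

By the last three results, $\det\rho\cdot\chi_p^3$ is unramified outside $p$ and crystalline of weight $0$ at $p$. It is thus everywhere unramified, and
\begin{equation}\label{E:det}
\det\rho=\chi_p^{-3}.
\end{equation}
We now use the information at $7$ provided by the Frey curve.

\begin{lemma}\label{L:seven}
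Let $\fq$ be a prime of $K$ above $7$. No eigenvalue $\lambda$ of $\rhobar(\Frob_\fq)$ satisfies $\lambda^3=7^3$.
\end{lemma}

\begin{proof}
Let $\tau\in\Z[\omega]$ be the trace of $\rho(\Frob_\fq)$. By Proposition~\ref{P:local}, Lemma~\ref{L:basic} and the trace formula, there is a cubic character $\varepsilon$ of $\F_7^*$, extended by $\varepsilon(0)=0$, such that
\[
\tau=\varepsilon(a)\sum_{x_1x_2x_3=2}\varepsilon(3-x_1-x_2-x_3).
\]
Up to order, the triples in $\F_7$ with product $2$ are
\[
112,\quad 133,\quad 144,\quad 156,\quad 224,\quad 235,\quad 266,\quad 346,\quad 455 .
\]
So $x_1+x_2+x_3$ takes the value $0$ nine times, each of $1,2,4$ three times, and each of $3,5,6$ six times. After renaming $\omega$ if necessary, $\varepsilon(\pm3)=\omega$ and $\varepsilon(\pm2)=\omega^2$. The sum equals $6+15\omega+9\omega^2=-3+6\omega$. Thus the products of $\tau$ with the cube roots of unity are
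\begin{equation}\label{E:traces}
-3+6\omega,\qquad -6-9\omega,\qquad 9+3\omega .
\end{equation}

The trace on $V_{\nu^{-1}}$ is $\overline\tau$. By duality and \eqref{E:det}, the characteristic polynomial of $\rho(\Frob_\fq)$ is
\[
Q(x)=x^3-\tau x^2+7\overline\tau x-7^3 .
\]
If $\zeta^3=1$, then $Q(7\zeta)=49\,(\overline{\zeta^2\tau}-\zeta^2\tau)$. By \eqref{E:traces}, this is $\pm49y\sqrt{-3}$ with $y\in\{3,6,9\}$, which is prime to $p$.
\end{proof}

\begin{proposition}\label{P:irred}
The representation $\rhobar|_{G_{K(\zeta_p)}}$ is irreducible.
\end{proposition}

\begin{proof}
Suppose first that $\rhobar$ is reducible. It has one or three constituents of dimension one, and these are permuted by the involution $\theta\mapsto(\theta^{\mathsf c})^{-1}\chi_p^{-2}$. So one of them satisfies
\begin{equation}\label{E:selfdual}
\theta\,\theta^{\mathsf c}=\chi_p^{-2}.
\end{equation}
By Lemma~\ref{L:unramified} and Proposition~\ref{P:steinberg}, $\theta^3$ is unramified outside $p$. Fontaine--Laffaille theory \cite{FL} and class field theory give $i,j\in\{0,1,2\}$ such that
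\[
\theta^3\bigl(\Frob_{(\alpha)}\bigr)=\alpha^{3i}\,\overline\alpha^{\,3j}\quad\text{in }\Fbar_p
\]
for all $\alpha\in\calO_K$ prime to $p$. Taking $\alpha=-1$ shows that $i\equiv j\pmod2$.

If $\{i,j\}=\{0,2\}$, then $\alpha=\sqrt{-3}$ gives $\theta^3(\Frob_{\fq_3})=-27$. By Proposition~\ref{P:steinberg} this value is $1$, $27$ or $729$, which forces $p\le7$. So $i=j$ and $\theta^3=\chi_p^{-3i}$. Since $\chi_p$ has order $p-1>6$ on $G_K$, equation \eqref{E:selfdual} gives $i=1$. This contradicts Lemma~\ref{L:seven}, so $\rhobar$ is irreducible.

Suppose now that $\rhobar$ becomes reducible over $K(\zeta_p)$. Then $\rhobar\cong\rhobar\otimes\kappa$ for a non-trivial character $\kappa$ of $\Gal(K(\zeta_p)/K)$. Comparing determinants shows that $\kappa$ is cubic, so $p\equiv1\pmod3$ and $p$ splits in $K$. Identify the characters of tame inertia at a prime above $p$ with elements of $\Q/\Z$, so that $\chi_p^{-1}$ corresponds to $1/(p-1)$. By \cite{FL}, those occurring in $\rhobar$ lie in the interval $[0,2/(p-1)]$. They cannot be stable under translation by $1/3$, which is a contradiction.
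\end{proof}

\subsection{Proof of Theorem~\ref{T:general}}

Suppose that $p\ge11$ and $3^8\mid a^3+b^3$. By Lemma~\ref{L:basic}, Lemma~\ref{L:unramified} and Proposition~\ref{P:steinberg}, the representation $\rho$ satisfies the four hypotheses of Theorem~\ref{T:galois}. The conclusion of that theorem contradicts Proposition~\ref{P:irred}. Hence $3^8\nmid a^3+b^3$.

This excludes $k\geq 8$ and $3\mid c$. If $k=1$, then $3\mid a^3+b^3$, so $9\mid a^3+b^3$ and again $3\mid c$. \qed

\begin{remark}
The Frey curve sees $v_3(m)$ only through its Tate parameter at $3$, and hence only modulo $p$. The triangle $\Theta$ depends on the actual size of $v_3(m)$. It is empty for $v_3(m)\le7$, and in particular for \eqref{E:pseudo}.
\end{remark}

\section{Small exponents for the equation $x^3+y^3=3z^n$}

Let $(a,b,c)$ be a non-trivial primitive solution of \eqref{E:main}. The two factors of $a^3+b^3$ have greatest common divisor $3$, and $v_3(a^2-ab+b^2)=1$. Hence
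\begin{equation}\label{E:factor}
a+b=s^n,\qquad a^2-ab+b^2=3t^n,\qquad 3\mid s,\qquad \gcd(t,6)=1
\end{equation}
for some non-zero integers $s,t$.

\begin{lemma}\label{L:four}
We have $n\ne4$.
\end{lemma}

\begin{proof}
Suppose that $n=4$ and write $s^2=3s_1$. Then \eqref{E:factor} gives $(a-b)^2=4t^4-27s_1^4$. So $\bigl(4t^2/s_1^2,\ 4t(a-b)/s_1^3\bigr)$ is a rational point with non-zero abscissa on
\[
A\colon Y^2=X^3-108X .
\]
We use descent by $2$-isogeny. For the isogenous curve $Y^2=X^3+27X$, the image of the descent map in $\Q^*/\Q^{*2}$ is $\{1,3\}$. For $A$, the image is a subgroup of $\langle-1,2,3\rangle$ containing $-3$. The quartic $w^2=du^4-(108/d)v^4$ has no $3$-adic point for $d=-1,2$, and no $2$-adic point for $d=-2$. So the image is $\{1,-3\}$ and $A$ has rank $0$. Its torsion subgroup is generated by $(0,0)$, which gives a contradiction.
\end{proof}

\begin{lemma}\label{L:fiveseven}
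We have $n\neq5,7$.
\end{lemma}

\begin{proof}
Suppose that $n=p\in\{5,7\}$. By Proposition~\ref{P:local}, $p\nmid a+b$. The element
\[
\frac12\Bigl(a-b+\frac{a+b}3\sqrt{-3}\Bigr)\in\calO_K
\]
has norm $t^p$ and is coprime to its conjugate. All units of $\calO_K$ are $p$-th powers, so this element equals $\gamma^p$ for some $\gamma=(u+v\sqrt{-3})/2\in\calO_K$.

The integer $L=(\gamma^p-\overline\gamma^{\,p})/(\gamma-\overline\gamma)$ satisfies
\[
vL=(a+b)/3=3^{p-1}(s/3)^p,\qquad L\equiv p\gamma^{p-1}\pmod{v\sqrt{-3}} .
\]
Since $p\nmid vL$, it follows that $\gcd(L,3v)=1$. So $L$ and $v/3^{p-1}$ are $p$-th powers of integers prime to $p$. In particular $v^{p-1}\equiv3^{(p-1)^2}\pmod{p^2}$.

For $p=5$ we have
\[
16L=5u^4-30u^2v^2+9v^4,\qquad v^4\equiv21\pmod{25}.
\]
Then $L\equiv-1\pmod5$, and so $L\equiv-1\pmod{25}$ because $L$ is a fifth power. This gives $u^4-u^2v^2\equiv4\pmod5$. But the left-hand side is $0$ or $2$ modulo $5$.

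For $p=7$ we have
\[
64L=7u^6-105u^4v^2+189u^2v^4-27v^6,\qquad v^6\equiv8\pmod{49}.
\]
Then $L\equiv1\pmod7$, and so $L\equiv1\pmod{49}$. With $y=u^2/v^2\in\F_7$, this gives $y^3-y^2-y=5$. But for $y=0,1,2,4$ the left-hand side takes the values $0,6,2,2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Every $n\ge3$ is divisible by $4$ or by an odd prime, so it suffices to treat these exponents. The case $n=3$ is classical \cite[Theorem~232]{HW}. The cases $n=4,5,7$ are Lemmas~\ref{L:four} and~\ref{L:fiveseven}. The primes $n\ge11$ are covered by Theorem~\ref{T:general} with $k=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014), 501--609.

\bibitem{BG} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019), 333--378.

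\bibitem{BBF} M. A. Bennett, C. Bruni and N. Freitas, \emph{Sums of two cubes as twisted perfect powers, revisited}, Algebra Number Theory 12 (2018), 959--999.

\bibitem{BLM} M. A. Bennett, F. Luca and J. Mulholland, \emph{Twisted extensions of the cubic case of Fermat's Last Theorem}, Ann. Sci. Math. Qu\'ebec 35 (2011), 1--15.

\bibitem{Ber} V. G. Berkovich, \emph{An analog of Tate's conjecture over local and finitely generated fields}, Int. Math. Res. Not. (2000), no.~13, 665--680.

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem{BCDF} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{A multi-Frey approach to Fermat equations of signature $(r,r,p)$}, Trans. Amer. Math. Soc. 371 (2019), 8651--8677.

\bibitem{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. 14 (2001), 843--939.

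\bibitem{BMS} Y. Bugeaud, M. Mignotte and S. Siksek, \emph{A multi-Frey approach to some multi-parameter families of Diophantine equations}, Canad. J. Math. 60 (2008), 491--519.

\bibitem{Car1} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012), 2311--2413.

\bibitem{Car2} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014), 1597--1646.

\bibitem{CS} I. Chen and S. Siksek, \emph{Perfect powers expressible as sums of two cubes}, J. Algebra 322 (2009), 638--656.

\bibitem{Chi} F. Chiba, \emph{The generalized Fermat equation $x^4+y^5=z^p$}, preprint, arXiv:2612.45399.

\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008), 1--181.

\bibitem{Dar} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's Last Theorem}, Duke Math. J. 102 (2000), 413--449.

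\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995), 513--543.

\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{Die} L. Dieulefait, \emph{The level $1$ weight $2$ case of Serre's conjecture}, Rev. Mat. Iberoam. 23 (2007), 1115--1124.

\bibitem{FL} J.-M. Fontaine and G. Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982), 547--608.

\bibitem{Fre} N. Freitas, \emph{On the Fermat-type equation $x^3+y^3=z^p$}, Comment. Math. Helv. 91 (2016), 295--304.

\bibitem{FKS} N. Freitas, A. Kraus and S. Siksek, \emph{Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem}, Adv. Math. 363 (2020), 106964.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

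\bibitem{HW} G. H. Hardy and E. M. Wright, \emph{An introduction to the theory of numbers}, 5th ed., Oxford University Press, 1979.

\bibitem{Ken} M. A. Kenku, \emph{On the number of $\Q$-isomorphism classes of elliptic curves in each $\Q$-isogeny class}, J. Number Theory 15 (1982), 199--202.

\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{On Serre's conjecture for $2$-dimensional mod $p$ representations of $\Gal(\Qbar/\Q)$}, Ann. of Math. 169 (2009), 229--253.

\bibitem{Kra} A. Kraus, \emph{Sur l'\'equation $a^3+b^3=c^p$}, Experiment. Math. 7 (1998), 1--13.

\bibitem{KO} A. Kraus and J. Oesterl\'e, \emph{Sur une question de B. Mazur}, Math. Ann. 293 (1992), 259--275.

\bibitem{Maz} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.

\bibitem{Moo} H. Moon, \emph{Finiteness results on certain mod $p$ Galois representations}, J. Number Theory 84 (2000), 156--165.

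\bibitem{Naj} F. Najman, \emph{Complete classification of torsion of elliptic curves over quadratic cyclotomic fields}, J. Number Theory 130 (2010), 1964--1968.

\bibitem{Poi} G. Poitou, \emph{Sur les petits discriminants}, S\'eminaire Delange--Pisot--Poitou 18 (1976/77), exp.~6.

\bibitem{RZ} M. Rapoport and Th. Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982), 21--101.

\bibitem{Rib} K. A. Ribet, \emph{On modular representations of $\Gal(\Qbar/\Q)$ arising from modular forms}, Invent. Math. 100 (1990), 431--476.

\bibitem{Ser} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.

\bibitem{Tat} J. Tate, \emph{The non-existence of certain Galois extensions of $\Q$ unramified outside $2$}, Contemp. Math. 174 (1994), 153--156.

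\end{thebibliography}

\end{document}
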